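\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lem}[prp]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{rmk}[prp]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\grad}{grad}

\title[Nonexistence of the exceptional series]{Generic points in tensor categories and the nonexistence of Deligne's exceptional series}
\author{Claude}
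\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a Lie algebra in a symmetric monoidal category over a field of characteristic zero. Assume that its Killing form is nondegenerate and that, as for the exceptional Lie algebras, $\tr(\ad x)^4$ is a constant multiple of $(\tr(\ad x)^2)^2$. We prove that $\dim\g$ belongs to an explicit list of $22$ integers. The nonnegative members of the list are $0,1,3,8,14,28,52,78,133,248$, and all of these occur. In particular, Deligne's conjecture that the exceptional Lie groups are interpolated by a one-parameter family of tensor categories is false.

We also rule out Cvitanovi\'c's $E_7$, $E_6$ and $F_4$ families. Thus the interpolation of Jordan algebras of degree two, which underlies the Capelli operators in $\mathsf{Rep}(O_t)$, has no analogue in degree three. The proof uses identities of Cayley--Capelli type to show that certain varieties inside the category are nonempty, and descends along the magic square to Hurwitz's theorem.
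\end{abstract}
\maketitle

\section{Introduction}

Let $J$ be a simple complex Jordan algebra of degree $r\geq2$, and let $a$ be the dimension of its off-diagonal Peirce spaces. The differential operators on $J$ that are invariant under the structure group have a natural basis of Capelli operators. Their eigenvalues are given by the Knop--Sahi polynomials in $r$ variables at the parameter $a/2$ \cite{Sahi,KS}. These polynomials are defined for generic $a$, whereas Jordan algebras exist only for special $a$. In degree two, where $J$ is a quadratic space of dimension $t=a+2$, Sahi, Salmasian and Serganova \cite{SSS} removed this discrepancy. They replaced $J$ by the generating object of Deligne's category $\mathsf{Rep}(O_t)$, for arbitrary $t\in\mathbb C$, and solved the Capelli eigenvalue problem there.

In degree three we have $a\in\{1,2,4,8\}$. To proceed as in \cite{SSS}, one needs a tensor category containing a cubic Jordan algebra with an arbitrary value of $a$. This is one part of a well-known conjectural picture. The four rows of Freudenthal's magic square are built from cubic Jordan algebras, and one expects each row to extend to a one-parameter family of categories.

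The last row has received the most attention. Attach to the Lie algebras
\[
A_1,\ A_2,\ G_2,\ D_4,\ F_4,\ E_6,\ E_7,\ E_8
\qquad\text{the values}\qquad
a=-\tfrac43,\,-1,\,-\tfrac23,\,0,\,1,\,2,\,4,\,8,
\]
and normalize the invariant form so that long roots have squared length $2$. Then in all eight cases (see \cite{Okubo,Del96,LM})
\begin{equation}\label{eq:E8}
\begin{gathered}
\tr(\ad x)^2=(6a+12)(x,x),\qquad \tr(\ad x)^4=(3a+12)(x,x)^2,\\
\dim\g=\frac{2(3a+7)(5a+8)}{a+4}.
\end{gathered}
\end{equation}
Following work of Vogel, Deligne \cite{Del96} observed that the small tensor powers of $\g$ decompose uniformly, for example $S^2\g=\one\oplus Y\oplus Y^*$. He conjectured that these decompositions come from a single semisimple tensor category over $\Q(a)$, containing a Lie algebra of the dimension given in \eqref{eq:E8}. Cvitanovi\'c \cite{Cvi} had found the same series, and similar series for the other three rows, by diagrammatic methods.

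There is much evidence for Deligne's conjecture. Cohen and de Man \cite{CdM} verified its predictions up to the fourth tensor power. Landsberg and Manivel \cite{LM} found uniform dimension formulas for infinitely many representations. Morrison, Snyder and Thurston \cite{MST} studied a quantum version. They separate the conjecture into \emph{consistency} (the diagrammatic relations do not force $1=0$) and \emph{sufficiency} (they evaluate every closed diagram). In the other direction, unpublished computer calculations of Thurston \cite{Thu} indicate that the $F_4$ and $E_6$ families have only finitely many points. We know of no earlier result that decides consistency for the exceptional series itself.

In this paper we show that consistency fails for all four rows. To state the results we need some definitions. Let $\Bbbk$ be a field of characteristic zero. A \emph{tensor category} is a $\Bbbk$-linear symmetric monoidal category in which $\one\neq0$. We do not assume that it is abelian or semisimple, or that $\End(\one)=\Bbbk$. A bilinear form is \emph{nondegenerate} if it is the evaluation morphism of a duality. Traces and dimensions are the categorical ones. A \emph{metric Lie algebra} is a Lie algebra object with a nondegenerate invariant symmetric form. An identity written with elements stands for the identity between morphisms obtained by polarizing it.

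\begin{dfn}\label{dfn:types}
Let $a\in\Bbbk$.
\begin{itemize}
\item[(i)] A \emph{structure of type $E_8(a)$}, for $a\neq-4$, is a metric Lie algebra satisfying \eqref{eq:E8}.
\item[(ii)] A \emph{structure of type $E_7(a)$} consists of a metric Lie algebra $\mathfrak l$ and an $\mathfrak l$-module $V$ of dimension $6a+8$ with an invariant symplectic form. We require that $\tr_V(\xi\eta)=(a+4)(\xi,\eta)$ for $\xi,\eta\in\mathfrak l$. We also require that the map $\mu:S^2V\to\mathfrak l$ defined by $(\mu(x,y),\xi)=\la\xi x,y\ra$ satisfies
\begin{equation}\label{eq:E7}
\mu(x,y)z-\mu(z,y)x=\la z,x\ra y-\tfrac12\la x,y\ra z+\tfrac12\la z,y\ra x.
\end{equation}
\item[(iii)] A \emph{structure of type $E_6(a)$} consists of dual objects $J,J^*$ of dimension $3a+3$, each with a symmetric trilinear form. Write $\la x,y\ra$ for the pairing of $x\in J$ and $y\in J^*$. Write $\times$ for the products $S^2J\to J^*$ and $S^2J^*\to J$ defined by the two forms. Put $z^\sharp=\frac12z\times z$, $N(x)=\frac13\la x,x^\sharp\ra$ and $N(y)=\frac13\la y^\sharp,y\ra$. We require
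\begin{equation}\label{eq:E6}
x^{\sharp\sharp}=N(x)x,\quad y^{\sharp\sharp}=N(y)y,\quad
\tr_J\big(z\mapsto y\times(x\times z)\big)=(a+2)\la x,y\ra.
\end{equation}
\item[(iv)] A \emph{structure of type $F_4(a)$} is an object $U$ of dimension $3a+2$ with a nondegenerate symmetric form and a product $*$ such that $(u*v,w)$ is symmetric in $u,v,w$, and
\begin{equation}\label{eq:F4}
(u*u,u*u)=\tfrac16(u,u)^2,\qquad \tr_U(w\mapsto u*w)=0.
\end{equation}
\end{itemize}
\end{dfn}

For $a=1,2,4,8$, the models for (ii), (iii) and (iv) are the Freudenthal triple system of a cubic Jordan algebra, the Jordan algebra with its dual, and its traceless part.

\section{Main results}

\begin{thmx}\label{thmA}
Let $\g$ be a Lie algebra in a tensor category, with nondegenerate Killing form and with $\dim\g\in\Bbbk$. Assume that
\[
\tr(\ad x)^4=c\,\big(\tr(\ad x)^2\big)^2\qquad\text{for some }c\in\Bbbk .
\]
Then $\dim\g$ is one of
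\begin{equation}\label{eq:list1}
0,\ 1,\ 3,\ 8,\ 14,\ 28,\ 52,\ 78,\ 133,\ 248,
\end{equation}
or one of the twelve negative integers $-n$ with
\begin{equation}\label{eq:list2}
n\in\{242,244,245,247,252,258,272,296,322,377,434,492\}.
\end{equation}
\end{thmx}

The values \eqref{eq:list1} are attained by the zero algebra, by $\mathfrak{osp}(1|2)$, and by the eight Lie algebras listed above. We do not know whether any of the twelve negative values is attained. They play no role in the next theorem.

\begin{thmx}\label{thmB}
Deligne's conjecture is false. More precisely, let $\Bbbk=\Q(a)$ with $a$ an indeterminate.
\begin{itemize}
\item[\rm(i)] The $\Bbbk$-linear symmetric monoidal category generated by a metric Lie algebra subject to the relations \eqref{eq:E8} is zero.
\item[\rm(ii)] No tensor category with $\End(\one)=\Bbbk$ contains a Lie algebra $\g$ with nondegenerate Killing form such that $\dim\g\notin\Z$ and $S^2\g=\one\oplus Y\oplus Y^*$, where $Y,Y^*$ and $\one$ are pairwise nonisomorphic and have endomorphism ring $\Bbbk$.
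\end{itemize}
\end{thmx}

\begin{thmx}\label{thmC}
If a tensor category contains a structure of type $E_7(a)$, $E_6(a)$ or $F_4(a)$, then $a\in\{0,1,2,4,8\}$ or $a$ is a negative rational number.
\end{thmx}

In particular, for generic $a$ no tensor category contains a cubic Jordan algebra whose traceless part satisfies \eqref{eq:F4}. The three-variable Knop--Sahi polynomials therefore cannot be realized by interpolating Jordan algebras, as the two-variable ones are in \cite{SSS}.

\begin{rmk}
The value $a=6$ gives $\dim\g=190$, and it has often been regarded as a missing point of the series. Landsberg and Manivel \cite{LM2} filled it with the non-reductive algebra $E_{7\frac12}$. By Theorem~\ref{thmA}, it cannot be filled by an algebra with nondegenerate Killing form in any tensor category.
\end{rmk}

The proofs follow the chain
\[
E_8(a)\ \Longrightarrow\ E_7(a)\ \Longrightarrow\ E_6(a)\ \Longrightarrow\ F_4(a)\ \Longrightarrow\ \text{composition algebra of dimension }a .
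\]
For vector spaces, each arrow consists of choosing a suitable element and decomposing under it. In a tensor category there may be no such element. We adjoin one, by passing to modules over the coordinate ring of the variety of all choices. The whole difficulty is to show that this ring is not zero.

For the later arrows we invert a polynomial, and a Cayley--Capelli identity shows that the polynomial is not nilpotent. The first arrow is harder, because the variety is the minimal nilpotent orbit, which is defined by equations. The key result is the following. Call $e\in\g$ \emph{extremal} if $[e,[e,y]]=-2(e,y)e$ for all $y$.

\begin{thmx}\label{thmD}
Let $\g\neq0$ be of type $E_8(a)$, and let $A=\bigoplus_kA_k$ be the coordinate ring of the cone of extremal elements. Assume that
\begin{equation}\label{eq:condE8}
(k+3a+5)(2k+3a+7)(k+2a+4)(2k+5a+8)\neq0\qquad\text{for all integers }k\geq1.
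\end{equation}
Then $A_k\neq0$ for every $k$.
\end{thmx}

\begin{rmk}
Several ingredients are borrowed. Adjoining points by base change to an ind-algebra is Deligne's technique \cite{Del02}. The descent by centralizers is that of Deligne and Gross \cite{DG}, and the algebra involved in it goes back to Freudenthal, Faulkner \cite{Fau} and \'E.~Cartan \cite{Car}. The scalars in Section~\ref{sec:descent} are the factors of classical $b$-functions \cite{Kim}. The factors in \eqref{eq:condE8} appear in the dimension formula of \cite{LM} for the Cartan powers of $\g$. The filtration in Section~\ref{sec:cone} is modelled on the curved Casimir method \cite{CS}. That Hurwitz's theorem is a statement about tensor categories is due to Rost \cite{Rost}.
\end{rmk}

\section{Generic points and base change}\label{sec:points}

We may extend scalars, so from now on $\Bbbk$ is algebraically closed. We may also replace the given category by a small subcategory containing the objects in question. This subcategory embeds fully faithfully, as a symmetric monoidal category, in its category of $\Bbbk$-linear presheaves with the Day convolution product \cite{Day}. We may therefore assume that
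\begin{itemize}
\item[$(*)$] the category is abelian and cocomplete, $\otimes$ commutes with colimits in each variable, and $\Gamma:=\Hom(\one,-)$ commutes with filtered colimits.
\end{itemize}

If $B\neq0$ is a commutative algebra in such a category, then the $B$-modules form a tensor category satisfying $(*)$. The functor $X\mapsto B\otimes X$ is symmetric monoidal, so it preserves traces, dimensions and all the structures of Definition~\ref{dfn:types}. We call this passage a \emph{base change}, and we do not change notation after performing one. Two examples will be used.
\begin{itemize}
\item[(a)] For $s\in\Gamma(B)$, the localization $B[s^{-1}]$ is the colimit of multiplication by $s$. We have $\Gamma(B[s^{-1}])=\Gamma(B)[s^{-1}]$. Hence $B[s^{-1}]\neq0$ if and only if $s$ is not nilpotent.
\item[(b)] The splitting algebra of a monic polynomial over $\Gamma(\one)$ is free of positive rank. Hence we can always adjoin the roots of such a polynomial.
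\end{itemize}

Let $V$ be dualizable. A \emph{point} of $V$ is an element of $\Gamma(B\otimes V)$ for some commutative algebra $B$. It is \emph{global} if $B=\one$. For fixed $B$ the points form an ordinary module over the commutative ring $\Gamma(B)$. The algebra $S(V^*)$ carries a universal point. Consequently a multilinear identity between morphisms holds if and only if it holds for all points, and we can compute with points as in ordinary algebra. From (a) we obtain:

\begin{lem}\label{lem:point}
If a polynomial $s\in\Gamma(S(V^*))$ is not nilpotent, then after a base change there is a global point $v$ of $V$ with $s(v)$ invertible.
\end{lem}

A sum $\sum_i$ over ``dual bases'' $z_i,z^i$ always means contraction of a bilinear expression with the coevaluation of $V$. Directional derivatives $\partial_z$ of polynomial maps are defined by polarization and obey the usual rules. The divergence of the identity map of $V$ is $\dim V$.

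\begin{lem}\label{lem:quadratic}
Let $U$ have a nondegenerate symmetric form, and assume that $n=\dim U\in\Bbbk\setminus2\Z^{\leq0}$. Then $p=(u,u)$ is not a zero divisor in $\Gamma(S(U^*))$. After a base change, $U$ has a global point of norm $1$.
\end{lem}

\begin{proof}
Let $\Delta$ be the Laplacian, and let $F$ be homogeneous of degree $m$. Iterating $\Delta(pF)=p\Delta F+(2n+4m)F$ gives
\[
\Delta^j(pF)=p\Delta^jF+2j\big(n+2(m-j+1)\big)\Delta^{j-1}F .
\]
Suppose that $pF=0$ and $F\neq0$. Take $j\geq1$ minimal with $\Delta^jF=0$. Then $m-j+1\geq0$, so the formula gives $\Delta^{j-1}F=0$, a contradiction. The last claim follows from Lemma~\ref{lem:point} and (b).
\end{proof}

\section{The cone of extremal elements}\label{sec:cone}

Let $\g$ be a metric Lie algebra with dual bases $x_i,x^i$. For a $\g$-module $X$, let $L_y$ denote the action of $y\in\g$, and put $L_i=L_{x_i}$. The Casimir operator of $X$ is $C=\sum L_{x_i}L_{x^i}$. On $X\otimes\g$ we have the operator $\Omega=\sum L_i\otimes\ad x^i$.

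\begin{lem}\label{lem:traces}
Assume that $\tr(\ad x)^2=2h(x,x)$ and $\tr(\ad x)^4=3b(x,x)^2$ with $h,b\in\Bbbk$. Then $C=2h$ on $\g$, and
\begin{align}
\tr(\ad x\ad y\ad z)&=h([x,y],z),\label{eq:tr3}\\
\tr(\ad w\ad x\ad y\ad z)&=b\big\{(w,x)(y,z)+(w,y)(x,z)+(w,z)(x,y)\big\}\label{eq:tr4}\\
&\quad+\tfrac h3\big\{([w,x],[y,z])+([x,y],[z,w])\big\}.\notag
\end{align}
If $\g\neq0$ and $d=\dim\g\in\Bbbk$, then
\begin{equation}\label{eq:dim}
b(d+2)=\tfrac{10}3h^2 .
\end{equation}
\end{lem}

\begin{proof}
Invariance of the form gives $(Cx,y)=\tr(\ad x\ad y)$. Since $\ad x$ is skew, reversing a product of $j$ such operators multiplies its trace by $(-1)^j$. Hence the left side of \eqref{eq:tr3} equals $\frac12\tr(\ad[x,y]\ad z)$, which proves \eqref{eq:tr3}.

Let $B_1,B_2,B_3$ be the traces of the products in the orders $wxyz$, $xwyz$, $wyxz$. They represent the three orders up to rotation and reversal. By polarization, $B_1+B_2+B_3$ is $3b$ times the first brace in \eqref{eq:tr4}. By \eqref{eq:tr3},
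\[
B_1-B_2=h([w,x],[y,z]),\qquad B_1-B_3=h([x,y],[z,w]).
\]
Adding the three equations gives \eqref{eq:tr4}. Finally, contracting $w$ with $x$ in \eqref{eq:tr4} gives $4h^2(y,z)=\big(b(d+2)+\frac23h^2\big)(y,z)$.
\end{proof}

For the rest of this section, $\g$ is of type $E_8(a)$. Thus
\[
b=a+4,\qquad h=3a+6=3b-6,\qquad bd=\tfrac{10}3h^2-2b .
\]
Pair $\Omega(y\otimes y)$ and $\Omega^2(y\otimes y)$ with $z\otimes w$. The results are $([y,z],[y,w])$ and $\tr((\ad y)^2\ad w\ad z)$. Therefore \eqref{eq:tr4} gives
\begin{equation}\label{eq:quad}
(\Omega-2)(\Omega+b)(y\otimes y)=b\,(y,y)\sum x_i\otimes x^i .
\end{equation}

\begin{lem}\label{lem:partial}
For any $\g$-module $X$, the partial traces over $\g$ of $1,\Omega,\dots,\Omega^4$ are the following endomorphisms of $X$:
\[
d,\qquad 0,\qquad 2hC,\qquad -h^2C,\qquad b(3C^2-hC)+\tfrac23h^3C .
\]
\end{lem}

\begin{proof}
Replacing $L_iL_j$ by $\frac12[L_i,L_j]$, and using $C=2h$ on $\g$, gives
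\begin{equation}\label{eq:basic}
\sum L_iL_j\otimes[x^i,x^j]=-h\sum L_i\otimes x^i .
\end{equation}
The partial trace of $\Omega^m$ is $\sum L_{i_1}\cdots L_{i_m}\tr(\ad x^{i_1}\cdots\ad x^{i_m})$. The cases $m\leq3$ follow from \eqref{eq:tr3} and \eqref{eq:basic}. For $m=4$ use \eqref{eq:tr4}. By \eqref{eq:basic}, the three terms of the first brace contribute $C^2$, $C^2-hC$ and $C^2$. Each term of the second brace contributes $h^2C$.
\end{proof}

We now define the cone. Identify $S(\g)$ with the polynomial functions of a point $e$ of $\g$, sending $y$ to $\ell_y:=(e,y)$. Put $y':=[y,e]$. Let $A$ be the quotient of $S(\g)$ by the ideal generated by $(2-\Omega)S^2\g$. This subobject is spanned by the quadrics $2\ell_y\ell_z-(y',z')$. Thus $A$ carries the universal extremal element, and over $A$ we have
\begin{equation}\label{eq:extremal}
y''=-2\ell_y\,e .
\end{equation}
The algebra $A$ is a graded $\g$-module with $A_1=\g$. Since $\Omega$ acts as $2$ on any two factors, the Casimir operator acts on $A_k$ by
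\[
C_k=2hk+2k(k-1)=2k(k+h-1).
\]

We regard $M_k:=A_k\otimes\g$ as the $\g$-valued polynomial functions of $e$ of degree $k$. Then $\Omega=0$ on $M_0$, and
\begin{equation}\label{eq:leibniz}
\Omega(\ell_w\phi)=\ell_w\,\Omega\phi+[w',\phi].
\end{equation}
For $k\geq1$, consider the $\g$-equivariant morphisms
\begin{align*}
\nabla&:A_k\to M_k,\ u\mapsto\textstyle\sum L_iu\otimes x^i, &
\delta&:M_k\to A_k,\ u\otimes y\mapsto L_yu,\\
\iota&:A_{k-1}\to M_k,\ u\mapsto ue, &
E&:M_{k-1}\to M_k,\ \phi\mapsto[\phi,e].
\end{align*}
The map $\nabla$ is a derivation with $\nabla\ell_w=w'$, and $\delta\nabla=C_k$. All four maps commute with the Casimir operator, which equals $C_k+2h+2\Omega$ on $M_k$. Hence
\begin{equation}\label{eq:intertwine}
\begin{gathered}
\Omega\nabla=-h\nabla,\qquad \delta\Omega=-h\delta,\\
\Omega\iota=-2(k+h-1)\iota,\qquad \Omega E=E(\Omega-2k-h+2).
\end{gathered}
\end{equation}

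Next put
\[
n(w,y):=(2-\Omega)(\ell_wy+\ell_yw)=2\ell_wy+2\ell_yw-[w',y]-[y',w].
\]
The Jacobi identity gives $[w',y]-[y',w]=[w,y]'$, so
\begin{equation}\label{eq:key}
[w',y]=\ell_wy+\ell_yw-\tfrac12n(w,y)+\tfrac12[w,y]' .
\end{equation}
By \eqref{eq:extremal} we have $[[y',y],e]=[y'',y]=2\ell_yy'$. Thus $[n(y,y),e]=0$, and by polarization
\begin{equation}\label{eq:ne}
[n(w,y),e]=0 .
\end{equation}

Define four subobjects of $M_k$:
\begin{align*}
\cK_k&=A_{k-1}\cdot\{\ell_wy-\ell_yw\},&\cN_k&=A_{k-1}\cdot\{n(w,y)\},\\
\cT_k&=E(M_{k-1}),&\cF_k&=\iota(A_{k-1}).
\end{align*}
Here $\cK_k$ and $\cN_k$ are the images of the indicated morphisms $A_{k-1}\otimes\g\otimes\g\to M_k$, and we set $\cK_0=0$. The algebra $A$ is quadratic and $\otimes$ is right exact. Therefore multiplication induces an isomorphism
\begin{equation}\label{eq:coker}
M_k/(\cK_k+\cN_k)\cong A_{k+1}.
\end{equation}

\begin{lem}\label{lem:chain}
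Let $k\geq1$ and
\[
R(z):=(z-k+1)(z+b)(z+k+h)(z+2k+2h-2).
\]
Then $R(\Omega)$ maps $\cK_k+\cN_k$ into $\nabla A_k$.
\end{lem}

\begin{proof}
By \eqref{eq:intertwine}, the subobjects $\cT_k$, $\cF_k$ and $\nabla A_k$ are stable under $\Omega$.

\smallskip\noindent\textbf{Step 1.} We show that $(\Omega-k+1)\cK_k\subseteq\cN_k+\cT_k$. Put
\[
G(w_0,\dots,w_k):=\sum_{i=0}^k\Big(\prod_{j\neq i}\ell_{w_j}\Big)w_i .
\]
By \eqref{eq:leibniz} and \eqref{eq:key},
\[
(\Omega-k+1)(\ell_{w_1}\cdots\ell_{w_k}w_0)\equiv G(w_0,\dots,w_k)\pmod{\cN_k+\cT_k}.
\]
The right side is symmetric in the $w_i$, which proves the claim.

\smallskip\noindent\textbf{Step 2.} We show that $(\Omega+b)\cN_k\subseteq\cT_k+\cF_k$. Let $n=n(w,y)$. By \eqref{eq:quad} we have $(\Omega+b)n=-2b(w,y)e$. By \eqref{eq:ne} and the Jacobi identity, $[z',n]=[[z,n],e]=E[z,n]$ for every $z$. The claim now follows from \eqref{eq:leibniz}.

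\smallskip\noindent\textbf{Step 3.} We show that $(\Omega+k+h)(\Omega+2k+2h-2)$ maps $\cT_k+\cF_k$ into $\nabla A_k$. We have
\[
\ell_{w_2}\cdots\ell_{w_k}w_1\equiv\tfrac1kG(w_1,\dots,w_k)\pmod{\cK_{k-1}},
\qquad EG(w_1,\dots,w_k)=\nabla(\ell_{w_1}\cdots\ell_{w_k}).
\]
Hence $\cT_k=\nabla A_k+E\cK_{k-1}$. For $k\geq2$, Step 1 and \eqref{eq:intertwine} give
\[
(\Omega+k+h)E\cK_{k-1}=E(\Omega-k+2)\cK_{k-1}\subseteq E(\cN_{k-1}+\cT_{k-1})\subseteq\cF_k .
\]
The last inclusion uses \eqref{eq:ne} and \eqref{eq:extremal}. Finally, $\Omega+2k+2h-2$ kills $\cF_k$.

\smallskip
The lemma follows by applying the three steps in succession.
\end{proof}

\subsection*{Proof of Theorem \ref{thmD}}
Suppose that $A_{k+1}=0$ for some $k\geq1$. By \eqref{eq:coker} and Lemma~\ref{lem:chain}, the image of $R(\Omega)$ on $M_k$ lies in $\nabla A_k$. On that subobject $\nabla\delta$ acts as $C_k$. Hence
\[
C_kR(\Omega)=\nabla\delta R(\Omega)=R(-h)\nabla\delta .
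\]
The partial trace of $\nabla\delta$ over $\g$ is $C_k$. Therefore
\begin{equation}\label{eq:kill}
C_k\big(\tr_\g R(\Omega)-R(-h)\big)=0\qquad\text{on }A_k .
\end{equation}

To evaluate this scalar, put $m=k+h-1$. Then $C_k=2km$ and
\[
R(z)=\big((z+1)(z+h)-km\big)(z+b)(z+2m).
\]
The coefficients of $z^3$, $z^2$ and $z^0$ in $R$ are
\[
h+1+b+2m,\qquad h-km+(h+1)(b+2m)+2mb,\qquad 2mb(h-km),
\]
and $R(-h)=km(h-b)(2m-h)$. Apply Lemma~\ref{lem:partial}, and substitute $b=\frac h3+2$ and $bd=\frac{10}3h^2-2b$. This gives
\begin{align*}
\tr_\g R(\Omega)-R(-h)
&=m\Big(24k^3+(48h-12)k^2+\big(\tfrac{94}3h^2-10h-12\big)k\\
&\hspace{5.2cm}+\tfrac{20}3h^3-\tfrac43h^2-8h\Big)\\
&=12\,m\,(2k+h+1)\big(k+\tfrac23h\big)\big(k+\tfrac56h-1\big)\\
&=6(k+3a+5)(2k+3a+7)(k+2a+4)(2k+5a+8).
\end{align*}
By \eqref{eq:condE8}, both this scalar and $C_k=2k(k+3a+5)$ are nonzero. So \eqref{eq:kill} forces $A_k=0$. Descending induction gives $\g=A_1=0$, a contradiction.\qed

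\section{Descent along the magic square}\label{sec:descent}

\begin{prp}\label{prp:87}
Let $\g\neq0$ be of type $E_8(a)$, and assume \eqref{eq:condE8}. Then after a base change there is a structure of type $E_7(a)$.
\end{prp}

\begin{proof}
\textbf{Step 1.} We construct an $\mathfrak{sl}_2$-triple. Let $y$ be the universal point of $\g$ over $S(\g)$, and consider $(e,y)\in\Gamma(A\otimes S(\g))$. Its $k$-th power corresponds, by duality, to the quotient map $S^k\g\to A_k$. By Theorem~\ref{thmD}, it is not nilpotent. After a base change and a rescaling of $y$, we thus have global points $e,y$ with $e$ extremal and $(e,y)=1$.

Put $H=[e,y]=-y'$, so that $[H,e]=2e$. Let $Z$ be the space of global points that commute with $e$. It is stable under $\ad H$, and by \eqref{eq:ne}
\[
(\ad H+2)y=\tfrac12n(y,y)\in Z .
\]
For $z\in Z$ we have $[H,z]=-w'$, where $w=[y,z]$ satisfies $\ell_w=0$. Bracketing the formula \eqref{eq:key} for $[y',w]$ with $e$ gives $[H,w']=w'+\ell_{[y,w]}e$. Hence $(\ad H-2)(\ad H-1)\ad H$ kills $Z$, and so $\ad H+2$ is invertible on $Z$. Choose $z\in Z$ with $(\ad H+2)z=\frac12n(y,y)$, and put $f=y-z$. Then $(e,H,f)$ is an $\mathfrak{sl}_2$-triple. By \eqref{eq:extremal}, $(e,f)=1$, and hence $(H,H)=2$.

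\smallskip\noindent\textbf{Step 2.} We have $(\ad e)^3=0$. The quotient of $U(\mathfrak{sl}_2)$ by the ideal generated by $e^3$ is the product of the matrix algebras of the simple modules of dimensions $1,2,3$. Hence $\g=\bigoplus_{j=-2}^2\g_j$ under $\ad H$. By \eqref{eq:extremal}, $\g_2$ is the copy of $\one$ spanned by $e$.

Let $\mathfrak l$ be the trivial isotypic component of $\g$, which is a metric Lie algebra, and let $V=\g_1$. Define $\la x,y\ra:=(f,[x,y])$ on $V$, so that $[x,y]=\la x,y\ra e$. This form is nondegenerate, because $\ad f:\g_1\to\g_{-1}$ is an isomorphism.

From $\tr(\ad H)^2=4h$ we get $\dim V=2h-4=6a+8$. Applying \eqref{eq:tr4} to $H,H,\xi,\eta$, with $\xi,\eta\in\mathfrak l$, gives $2\tr_V(\xi\eta)=2b(\xi,\eta)$.

For $x,y\in V$, the symmetrization of $[x,[y,f]]$ commutes with $e$, so it lies in $\mathfrak l$. Its pairing with $\xi\in\mathfrak l$ is $\la\xi x,y\ra$. Therefore
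\[
[x,[y,f]]=\mu(x,y)+\tfrac12\la x,y\ra H .
\]
Now \eqref{eq:E7} is the Jacobi identity
\[
[z,[x,[y,f]]]-[x,[z,[y,f]]]=\la z,x\ra[e,[y,f]]=-\la z,x\ra y.\qedhere
\]
\end{proof}

\begin{prp}\label{prp:76}
Suppose that a structure of type $E_7(a)$ is given, and that
\begin{equation}\label{eq:condE7}
(a+3+2k)(2a+3+2k)(3a+4+2k)\neq0\qquad\text{for all integers }k\geq0 .
\end{equation}
Then after a base change there is a structure of type $E_6(a)$.
\end{prp}

\begin{proof}
We use the equivariance $[\xi,\mu(x,y)]=\mu(\xi x,y)+\mu(x,\xi y)$ throughout. For a point $v$ of $V$ put
\[
\mu_v=\mu(v,v),\qquad t=\mu_vv,\qquad q=(\mu_v,\mu_v)=\la t,v\ra .
\]
From $[\mu_v,\mu_v]=0$ we get $\mu(t,v)=0$. By \eqref{eq:E7},
\begin{equation}\label{eq:vvz}
\mu_vz-\mu(z,v)v=\tfrac32\la z,v\ra v .
\end{equation}
Take $z=t$ in \eqref{eq:vvz}, and then expand $[\mu_v,\mu(t,v)]=0$. This gives
\begin{equation}\label{eq:mut}
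\mu_vt=\tfrac32qv,\qquad \mu(t,t)=-\tfrac32q\mu_v .
\end{equation}

\smallskip\noindent\textbf{Step 1.} We show that $q$ is not nilpotent. We have $\partial_zq=4\la t,z\ra$, and by \eqref{eq:vvz} we have $\partial_zt=3\mu_vz-3\la z,v\ra v$. Choose dual bases with $\sum\la z_i,w\ra z^i=w$, and write $\partial_i=\partial_{z_i}$. The trace axiom says that
\[
\sum\mu(\xi z_i,z^i)=(a+4)\xi .
\]
Contracting $x$ with $z$ in \eqref{eq:E7} gives
\[
2\sum\mu(v,z_i)z^i=-(\dim V+1)v .
\]
Together with \eqref{eq:mut}, these yield
\begin{align*}
\sum\mu\big(\partial_i(q^kt),z^i\big)&=3(a+3+2k)\,q^k\mu_v,\\
\sum\partial_i(q^k\mu_v)\,z^i&=-3(2a+3+2k)\,q^kv,\\
\sum\la\partial_i(q^kv),z^i\ra&=2(3a+4+2k)\,q^k .
\end{align*}
If $q^{k+1}=0$, then differentiation gives $q^kt=0$. By \eqref{eq:condE7}, the three formulas give in turn $q^k\mu_v=0$, $q^kv=0$ and $q^k=0$. By descending induction $1=0$, which is absurd.

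\smallskip\noindent\textbf{Step 2.} After a base change, $v$ is global and $\frac32q=r^2$ with $r$ invertible. By \eqref{eq:mut} and $\mu(t,v)=0$, the points $p_\pm=v\pm t/r$ satisfy $\mu(p_\pm,p_\pm)=0$ and $\la p_+,p_-\ra=2q/r$. After rescaling we may assume that $\la p_+,p_-\ra=1$.

Put $\nu=\mu(p_+,p_-)$. By \eqref{eq:E7}, $\nu p_\pm=\pm\frac32p_\pm$. For $z$ orthogonal to $p_+$ and $p_-$, the same identity gives
\begin{equation}\label{eq:nu}
\mu(z,p_-)p_+=(\nu+\tfrac12)z,\qquad \mu(z,p_+)p_-=(\nu-\tfrac12)z .
\end{equation}
By equivariance, $\mu(\xi p_\pm,p_\pm)=0$ for all $\xi\in\mathfrak l$. Hence \eqref{eq:nu} implies $\mu((\nu\pm\frac12)z,p_\pm)=0$. Applying \eqref{eq:nu} once more gives $(\nu^2-\frac14)z=0$.

The eigenspace decomposition of $\nu$ is therefore
\[
V=\one p_-\oplus J\oplus J^*\oplus\one p_+,
\]
with eigenvalues $-\frac32,-\frac12,\frac12,\frac32$. Moreover $\mu(J,p_-)=0$ and $\mu(J^*,p_+)=0$. The symplectic form puts $J$ and $J^*$ in duality, so both have dimension $3a+3$.

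\smallskip\noindent\textbf{Step 3.} For $x\in J$ and $y\in J^*$, put $\eta_x=-\mu(x,p_+)$ and $\zeta_y=\mu(y,p_-)$. These operators raise and lower the eigenvalue of $\nu$ by $1$, respectively. By \eqref{eq:nu} and invariance of the form,
\[
\eta_xp_-=x,\qquad \eta_xy=\la x,y\ra p_+,\qquad \zeta_yp_+=y,\qquad \zeta_yx=\la x,y\ra p_- .
\]
By equivariance and $\mu(J^*,p_+)=0$, the $\eta_x$ commute with each other. Likewise the $\zeta_y$ commute with each other. So the products $x_1\times x_2:=\eta_{x_1}x_2$ and $y_1\times y_2:=\zeta_{y_1}y_2$ come from symmetric trilinear forms.

With $s$ an indeterminate, we have
\begin{align*}
\exp(s\eta_x)p_-&=p_-+sx+s^2x^\sharp+s^3N(x)p_+,\\
\exp(s\zeta_y)p_+&=p_++sy+s^2y^\sharp+s^3N(y)p_- .
\end{align*}
By equivariance, each of these vectors $w$ satisfies $\mu(w,w)=0$. The coefficients of $s^2$ and $s^4$ give
\begin{align*}
\mu(x,x)&=-2\zeta_{x^\sharp},&\mu(x^\sharp,x^\sharp)&=2N(x)\eta_x,\\
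\mu(y,y)&=2\eta_{y^\sharp},&\mu(y^\sharp,y^\sharp)&=-2N(y)\zeta_y .
\end{align*}
Taking $y=x^\sharp$ gives $\eta_{x^{\sharp\sharp}}=N(x)\eta_x$, so $x^{\sharp\sharp}=N(x)x$. Taking $x=y^\sharp$ gives $y^{\sharp\sharp}=N(y)y$.

Finally $(\eta_x,\zeta_y)=\la x,y\ra$, so $\tr_V(\zeta_y\eta_x)=(a+4)\la x,y\ra$. The summands $\one p_-$ and $J^*$ each contribute $\la x,y\ra$ to this trace, and $\one p_+$ contributes $0$. This proves the last identity in \eqref{eq:E6}.
\end{proof}

\begin{prp}\label{prp:64}
Suppose that a structure of type $E_6(a)$ is given, and that $a$ is not a negative integer. Then after a base change there is a structure of type $F_4(a)$.
\end{prp}

\begin{proof}
On $J$ we have $\partial_zN=\la z,x^\sharp\ra$. Let $z_i\in J$ and $z^i\in J^*$ be dual bases. The trace identity in \eqref{eq:E6} says that $\sum z^i\times(z_i\times x)=(a+2)x$. Also $x^\sharp\times x^\sharp=2N(x)x$. Hence
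\begin{align*}
\sum z^i\times\partial_i(N^kx^\sharp)&=(a+2+2k)N^kx,\\
\sum\la\partial_i(N^kx),z^i\ra&=3(a+1+k)N^k .
\end{align*}
As before, $N^{k+1}=0$ implies $N^k=0$, so $N$ is not nilpotent. After a base change there is a global point $c$ of $J$ with $N(c)=1$.

Put $c'=c^\sharp$. Then $c'^\sharp=c$, $\la c,c'\ra=3$ and $N(c')=1$. Differentiating the first two identities of \eqref{eq:E6} at $c$ and $c'$ gives
\[
c'\times(c\times x)=x+\la x,c'\ra c,\qquad c\times(c'\times y)=y+\la c,y\ra c' .
\]
Let $U\subseteq J$ be the annihilator of $c'$. It is a direct summand of dimension $3a+2$. The map $u\mapsto c\times u$ identifies $U$ with the annihilator of $c$ in $J^*$. Thus $(u,w):=-\la u,c\times w\ra$ is a nondegenerate symmetric form on $U$.

Define $*$ on $U$ by $(u*w,z)=\frac12\la z,u\times w\ra$. Then
\[
u\times w=-2c\times(u*w)-\tfrac13(u,w)c',\qquad c'\times(u\times w)=-2u*w-\tfrac23(u,w)c .
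\]
Consequently
\[
0=2\la N(u)u,c'\ra=2\la u^{\sharp\sharp},c'\ra=\la c'\times u^\sharp,u^\sharp\ra=-(u*u,u*u)+\tfrac16(u,u)^2 .
\]
The operator $z\mapsto c'\times(u\times z)$ on $J=\one c\oplus U$ sends $c$ to $u$. So its trace is $-2\tr_U(w\mapsto u*w)$. By \eqref{eq:E6}, this trace equals $(a+2)\la u,c'\ra=0$.
\end{proof}

\section{Jordan frames and Hurwitz's theorem}

\begin{prp}\label{prp:F4}
Suppose that a structure $U$ of type $F_4(a)$ is given, and that $a\notin\Z^{\leq0}$ and $3a+2\notin2\Z^{\leq0}$. Then $a\in\{1,2,4,8\}$.
\end{prp}

\begin{proof}
The polarization of \eqref{eq:F4} is
\begin{multline}\label{eq:pol}
(x*y,z*w)+(x*z,y*w)+(x*w,y*z)\\
=\tfrac16\big\{(x,y)(z,w)+(x,z)(y,w)+(x,w)(y,z)\big\}.
\end{multline}
For a point $u$ put $s=u*u$, $p_2=(u,u)$ and $p_3=(s,u)$. Then \eqref{eq:pol} gives
\begin{equation}\label{eq:table}
(s,s)=\tfrac16p_2^2,\qquad u*s=\tfrac16p_2u,\qquad s*s=\tfrac13p_3u-\tfrac16p_2s .
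\end{equation}

\smallskip\noindent\textbf{Step 1.} We show that $D:=p_2^3-6p_3^2$ is not nilpotent. We have $\grad D=6p_2^2u-36p_3s$. By \eqref{eq:F4},
\[
(\grad D,\grad D)=36p_2^2D,\qquad \Delta D=6(\dim U+1)p_2^2 .
\]
Therefore
\[
\Delta D^{k+1}=18(k+1)(a+1+2k)\,p_2^2D^k .
\]
By Lemma~\ref{lem:quadratic}, $D^{k+1}=0$ implies $D^k=0$. This proves the claim.

\smallskip\noindent\textbf{Step 2.} After a base change, $u$ is global, $D$ is invertible, and $X^3-\frac12p_2X-\frac13p_3$ has roots $u_1,u_2,u_3$ in $\Gamma(\one)$. Let $\mathfrak a\subset\Gamma(\one)^3$ be the module of triples with sum zero. Give it the standard form, and the product obtained by projecting the componentwise product to $\mathfrak a$.

The element $\bar u=(u_1,u_2,u_3)$ has the same invariants $p_2,p_3$ as $u$, and it satisfies \eqref{eq:table}. The Gram determinant of $\bar u$ and $\bar u*\bar u$ is $D/6$, so they form a basis of $\mathfrak a$. Hence $\bar u\mapsto u$ extends to an isometric embedding of algebras. We obtain global points $\varepsilon_1,\varepsilon_2,\varepsilon_3$ of $U$ with
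\[
\varepsilon_1+\varepsilon_2+\varepsilon_3=0,\qquad(\varepsilon_i,\varepsilon_j)=\delta_{ij}-\tfrac13,\qquad\varepsilon_i*\varepsilon_i=\tfrac13\varepsilon_i .
\]

Let $W=\mathfrak a^\perp$, which has dimension $3a$. Multiplication by $\varepsilon_i$ restricts to a self-adjoint operator $T_i$ on $W$. This multiplication is traceless on $U$ and on $\mathfrak a$, so $\tr T_i=0$. Taking $x=y=\varepsilon_i$ in \eqref{eq:pol} gives $2T_i^2+\frac13T_i=\frac19$.

Thus the operators $P_i=\frac13-2T_i$ are self-adjoint idempotents with sum $1$ and trace $a$. For $i\neq j$, the sum $P_i+P_j$ is idempotent, and this forces $P_iP_j=0$. So $W$ is an orthogonal sum $W_1\oplus W_2\oplus W_3$ with $\dim W_i=a$. An element $\varepsilon\in\mathfrak a$ acts on $W_i$ by the scalar $-\frac12(\varepsilon,\varepsilon_i)$.

Take $x=\varepsilon$, $y\in W_i$, $z\in W_j$ and $w\in W_l$ in \eqref{eq:pol}. We get
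\[
(\varepsilon,\varepsilon_i+\varepsilon_j+\varepsilon_l)\,(y*z,w)=0 .
\]
So $(y*z,w)=0$ unless $i,j,l$ are distinct. It follows that $y*y=-\frac12(y,y)\varepsilon_i$, and that $W_i*W_j\subseteq W_l$ for distinct $i,j,l$. Applying \eqref{eq:pol} to $y,y,z,z$ with $i\neq j$ now gives
\[
(y*z,y*z)=\tfrac18(y,y)(z,z).
\]

\smallskip\noindent\textbf{Step 3.} Put $y\cdot z=\sqrt8\,y*z$. By Lemma~\ref{lem:quadratic}, after a base change there are global points $y_0\in W_1$ and $z_0\in W_2$ of norm $1$. Multiplication by $y_0$ on $W_2\oplus W_3$ is a self-adjoint isometry, hence an involution. The same holds for $z_0$ on $W_1\oplus W_3$. Therefore the product
\[
x_1x_2:=(z_0\cdot x_1)\cdot(y_0\cdot x_2)
\]
on $O:=W_3$ has the unit $y_0\cdot z_0$ and satisfies $(x_1x_2,x_1x_2)=(x_1,x_1)(x_2,x_2)$. In other words, $O$ is a composition algebra of dimension $a$.

\smallskip\noindent\textbf{Step 4.} We finish with the classical doubling argument. Put $\bar x=2(x,1)1-x$. We use the standard identities
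\[
x(\bar xz)=(x,x)z,\qquad (xy,z)=(y,\bar xz),\qquad \overline{xy}=\bar y\bar x .
\]
We also use the doubling lemma: if $B$ is a nondegenerate unital subalgebra and $w\perp B$ has norm $1$, then $B\oplus Bw$ is a subalgebra, the Cayley--Dickson double of $B$ \cite[Ch.~1]{SV}. The proofs of these facts use only polarization and nondegeneracy, so they apply to points.

Assume that $a\notin\{1,2,4\}$. For $m=1,2,4$ we then have $a-m\notin2\Z^{\leq0}$. So if $B$ is spanned by $m$ orthonormal global points, Lemma~\ref{lem:quadratic} applies to $B^\perp$. Start with $B=\Bbbk1$ and double three times. After a base change, we obtain a copy $B$ of the octonions over $\Bbbk$ among the global points of $O$.

Let $w$ be any point of $B^\perp$, and let $x,y,z\in B$. We have $\bar w=-w$, so polarizing the first standard identity gives $x(wz)=w(\bar xz)$. In particular $xw=w\bar x$, and hence
\[
x(yw)=x(w\bar y)=w(\bar x\bar y)=(yx)w .
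\]
Since $zw$ also lies in $B^\perp$, we can evaluate $x(y(zw))$ in two ways. This gives
\[
\big((zy)x-z(yx)\big)w=0 .
\]
Some associator in $B$ has nonzero norm, so $w=0$. Thus $B^\perp=0$, and its dimension $a-8$ vanishes.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

\subsection*{Proof of Theorem \ref{thmC}}
Suppose that $a$ is neither zero nor a negative rational number. Then the hypotheses on $a$ in Propositions~\ref{prp:76}, \ref{prp:64} and~\ref{prp:F4} all hold. Applying the relevant ones in turn gives $a\in\{1,2,4,8\}$.\qed

\subsection*{Proof of Theorem \ref{thmA}}
Put $d=\dim\g$. We may assume that $d\neq0$, so that $\g\neq0$. Lemma~\ref{lem:traces} applies to every nonzero multiple of the Killing form, with $h\neq0$. So \eqref{eq:dim} shows that $d\neq-2$. Consider the equation
\begin{equation}\label{eq:bd}
b(d+2)=30(b-2)^2,\qquad\text{that is,}\qquad d=30b-122+\frac{120}b .
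\end{equation}
Its two roots have product $4$, and neither root is $2$.

Let $b$ be either root. Scale the form on $\g$ so that $h=3b-6$. By \eqref{eq:dim}, we then have $\tr(\ad x)^4=3b(x,x)^2$. Thus $\g$ is of type $E_8(a)$ with $a=b-4$.

By Propositions~\ref{prp:87}, \ref{prp:76}, \ref{prp:64} and~\ref{prp:F4}, either $b\in\{5,6,8,12\}$ or one of their hypotheses on $a$ fails. The failures occur at the following values, where $k$ denotes an integer.
\[
\begin{array}{lll}
\text{Proposition \ref{prp:87}:}& b=\frac{7-k}3,\ \ \frac{5-2k}3,\ \ \frac{4-k}2,\ \ \frac{12-2k}5 &(k\geq1),\\[1.5mm]
\text{Proposition \ref{prp:76}:}& b=1-2k,\ \ \frac52-k,\ \ \frac{8-2k}3&(k\geq0),\\[1.5mm]
\text{Proposition \ref{prp:64}:}& b=3-k&(k\geq0),\\[1.5mm]
\text{Proposition \ref{prp:F4}:}& b=4-k,\ \ \frac{10-2k}3&(k\geq0).
\end{array}
\]
Hence both roots of \eqref{eq:bd} are rational. Each root either belongs to
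\[
\Big\{\tfrac52,\ \tfrac83,\ 3,\ \tfrac{10}3,\ 4,\ 5,\ 6,\ 8,\ 12\Big\},
\]
or is less than $2$ and belongs to $\frac12\Z\cup\frac13\Z\cup\frac25\Z$.

If the roots are positive, the larger one exceeds $2$, so it lies in the displayed set. Then \eqref{eq:bd} gives $d=1,3,8,14,28,52,78,133,248$, respectively.

If the roots are negative, one of them lies in $[-2,0)$. For that root
\[
-b\in\Big\{2,\ \tfrac53,\ \tfrac85,\ \tfrac32,\ \tfrac43,\ \tfrac65,\ 1,\ \tfrac45,\ \tfrac23,\ \tfrac12,\ \tfrac25,\ \tfrac13\Big\},
\]
and \eqref{eq:bd} gives the twelve values in \eqref{eq:list2}, in that order.\qed

\subsection*{Proof of Theorem \ref{thmB}}
(i) If the category were nonzero, its generator would satisfy the hypotheses of Theorem~\ref{thmA}. Its dimension is a nonconstant rational function of $a$, so this is impossible.

(ii) Use the Killing form as the metric. Since $\dim\g\neq0$, the element $\sum x_i\otimes x^i$ spans a direct summand $\one$ of $S^2\g$. By the Krull--Schmidt theorem its orthogonal complement is isomorphic to $Y\oplus Y^*$. The operator $\Omega$ preserves this complement. A morphism between $Y$ and $Y^*$ cannot be invertible, so a composite $Y\to Y^*\to Y$ or $Y^*\to Y\to Y^*$ is zero. Hence $\Omega$, which is a $2\times2$ matrix of morphisms on $Y\oplus Y^*$, satisfies $(\Omega-\alpha)(\Omega-\beta)=0$ there, where $\alpha,\beta\in\Bbbk$ are its diagonal entries. Therefore
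\[
(\Omega-\alpha)(\Omega-\beta)(x\otimes x)=\gamma\,(x,x)\sum x_i\otimes x^i
\]
for some $\gamma\in\Bbbk$. Now pair this identity with $x\otimes x$. The term with $\Omega$ gives $([x,x],[x,x])=0$, and the term with $\Omega^2$ gives $\tr(\ad x)^4$. So $\tr(\ad x)^4=(\gamma-\alpha\beta)(x,x)^2$. By Theorem~\ref{thmA}, $\dim\g\in\Z$, a contradiction.

The Lie algebra in Deligne's conjecture would have all the properties listed in (ii). Hence the conjecture is false.\qed

\end{document}
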